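\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\def\Pf{\noindent{\bf Proof.\ }}
\def\eop{\hfill$\square$\medskip}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\t{\mathfrak{t}}
\def\W{{\cal W}}
\def\ch{{\rm ch}}
\def\II{I\!I}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{The twisted denominator identities of bosonic strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
The physical states of a self-dual Lorentzian vertex algebra of central charge~$26$ form a generalized Kac-Moody algebra. We show that its denominator function, twisted by any symmetry of finite order with fixed lattice of rank at least~$2$, is an automorphic product of singular weight. The expansions at the other cusps are again twisted denominator functions. This gives a version of generalized moonshine for all holomorphic vertex operator algebras of central charge~$24$.
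\end{abstract}


\section{Introduction}

H\"ohn and Scheithauer \cite{HS} glued a lattice orbifold of central charge~$12$ to a Lorentzian lattice and obtained a vertex algebra of central charge~$26$. Its BRST-cohomology is a generalized Kac-Moody algebra of rank~$14$. They found the simple roots by showing that the denominator function is an automorphic product of singular weight. One advantage of such a construction over generators and relations is that the symmetries of the vertex algebra act on the Lie algebra. Each symmetry $h$ has a twisted denominator function
$$\Phi_h=e^\rho\prod_{\lambda>0}\det\big(1-e^\lambda h\,|\,\g_\lambda\big),$$
where $\lambda$ runs through the projections of the positive roots to the fixed space of~$h$. In this paper we extend the theorem of \cite{HS} from $h=1$ to arbitrary $h$, and from their vertex algebra to all self-dual ones.

Several cases are known. Untwisted denominator functions are treated in \cite{B90,HS03,HS}, in \cite{Mo} for ten elements of $M_{23}$, and in \cite{DSW,SWW1} for the vertex operator algebras in Schellekens' list. Borcherds conjectured that the twists of the fake monster algebra by elements of ${\rm Co}_0$ are automorphic forms of singular weight \cite[\S15]{B95}. This was proved by Scheithauer \cite{S} for squarefree level and by Wang and Williams \cite{WW1} in general. In rank~$2$, twisted denominator identities underlie the proofs of monstrous moonshine by Borcherds \cite{B92} and of Norton's generalized moonshine by Carnahan \cite{Ca}. To our knowledge the twists of the other algebras, including that of \cite{HS}, have not been studied.

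\medskip

Our main result, Theorem~\ref{main}, says that $\Phi_h$ is an automorphic product of singular weight $n/2-1$ on ${\rm O}(n,2)$ whenever the fixed lattice of $h$ has rank $n\geq2$. There is no condition on the order, the level or the anomaly of $h$, and the proof uses no tables. Moreover the expansion of this product at any other cusp is a twisted denominator function of another algebra of the same kind. For algebras of rank at least~$3$ the sum side is given in Theorem~\ref{identity}.

The result can be restated in terms of commuting pairs. Let $g$ and $h$ be commuting automorphisms of finite order of a holomorphic vertex operator algebra (VOA) of central charge~$24$. Then $g$ defines a Lie algebra, $h$ acts on it, and the resulting automorphic products $\Phi_{g,h}$ are permuted by ${\rm SL}_2(\Z)$ as in Norton's conjecture (Theorem~\ref{moonshine}). For the Leech lattice VOA the pairs $(1,h)$ give the theorem of Wang and Williams, and one pair $(g,1)$ gives that of \cite{HS}. For the moonshine module we recover the genus zero property proved by Carnahan. Every $\Phi_h$ with $n\geq3$ comes from the Leech lattice. It follows that the eta products of positive weight attached to commuting pairs in ${\rm Co}_0$ have a Hecke property (Theorem~\ref{hecke}). Properties of this kind were found case by case in \cite{Mas,Mar}.

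\medskip

The idea is to take the orbifold by $h$ while adding a second hyperbolic plane to the lattice. This produces a VOA with trivial weight one space whose modules are indexed by the discriminant group of a lattice of signature $(n,2)$. Its character is the input for the singular theta correspondence. Gluing a cyclic orbifold to one hyperbolic plane is the construction of \cite{Ca,Mo,PPV}. Products attached to commuting pairs appear for Mathieu moonshine in \cite{PV}. The relation between one-dimensional cusps and holomorphic VOAs is taken from \cite{DSW}.

We do not prove a converse. There are only finitely many automorphic products of singular weight with $n\geq3$ \cite{LW}, and those on lattices splitting two unimodular hyperbolic planes are classified in \cite{SWW2}. The ones with $n$ odd, such as the forms of weight $1/2$ in \cite{GN}, are not of the form $\Phi_h$ (Corollary~\ref{leech}). We have not been able to decide whether all those with $n$ even are.

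\medskip

The paper is organized as follows. Section~2 introduces self-dual vertex algebras and their orbifolds, and Section~3 the associated automorphic products. In Section~4 we identify these products with twisted denominator functions. Section~5 deals with commuting pairs.


\section{Self-dual vertex algebras}

In this section we show that one or two commuting automorphisms of a self-dual vertex algebra can be absorbed into its lattice. We write $e(x)=e^{2\pi ix}$.

\subsection{Pointed vertex operator algebras and lattices}

A VOA is strongly rational if it is simple, rational, $C_2$-cofinite, self-contragredient and of CFT type. Holomorphic VOAs are always assumed to be strongly rational. We call a strongly rational VOA $U$ {\it pointed\/} if its irreducible modules are simple currents and all of them except $U$ have positive conformal weight.

We use the following facts about a pointed VOA $U$ of central charge $c$ \cite[Sections 3 and 4]{EMS}. The irreducible modules $U(a)$ are indexed by a discriminant form $A(U)$ of signature $c$ modulo~$8$, whose quadratic form $Q$ is the conformal weight modulo~$1$. Their direct sum is an abelian intertwining algebra. The functions $\eta^c\,\ch_{U(a)}$ form a modular form of weight $c/2$ for the Weil representation of $A(U)$. For an isotropic subgroup $H$ the sum $\bigoplus_{a\in H}U(a)$ is a pointed VOA with discriminant form $H^\perp/H$.

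\begin{de}\rm
A {\it pair\/} $P=(U,M)$ consists of a pointed VOA $U$ and an even lattice $M$, together with a surjective homomorphism $\varphi:M'\to A(U)$ with kernel $M$ such that $Q(\varphi\lambda)=-\lambda^2/2$ modulo~$1$. Its {\it self-dual vertex algebra\/} is
$$W(P)=\bigoplus_{\lambda\in M'}\pi_\lambda\otimes U(\varphi\lambda),$$
where $\pi_\lambda$ is the Fock module of momentum $\lambda$ for the Heisenberg algebra of $M\otimes\C$. The signature of $P$ is that of $M$, and its central charge is that of $W(P)$.
\end{de}

The vertex algebra of \cite{HS} belongs to the pair $(V_K^+,\sqrt2D_{12}\oplus\II_{1,1})$ with $K=\sqrt2D_{12}^+$. If $M$ is positive definite, then $W(P)$ is a holomorphic VOA.

\begin{lem}\label{restrict}
Let $P=(U,M)$ be a pair and $E\subset M\otimes\Q$ a positive definite subspace. Put $U[E]=\bigoplus_{\lambda\in M'\cap E}\pi^E_\lambda\otimes U(\varphi\lambda)$, where $\pi^E_\lambda$ is the Fock module for~$E$. Then $(U[E],M\cap E^\perp)$ is a pair with the same vertex algebra as $P$.
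\end{lem}

\Pf
Let $M_1=M\cap E^\perp$ and $M_2=M\cap E$. Then $W(P)$ is the extension of $V_{M_1}\otimes(V_{M_2}\otimes U)$ by the isotropic subgroup $S=M'/(M_1\oplus M_2)$ of $M_1'/M_1\times A(V_{M_2}\otimes U)$. Counting orders gives $S=S^\perp$. The group $S$ meets the first factor trivially and the second in $J=(M'\cap E)/M_2$. Hence it defines an anti-isometry from $M_1'/M_1$ onto $J^\perp/J=A(U[E])$.
\eop

Let $V$ be a holomorphic VOA of central charge~$24$. By \cite[Theorem~3]{DM1},
\begin{equation}\label{DM}
V_1=0,\quad\text{or}\quad V\cong V_\Lambda\ \text{and}\ \dim V_1=24,\quad\text{or}\quad \dim V_1>24,
\end{equation}
where $\Lambda$ is the Leech lattice. Furthermore $V=W(P)$ for a positive definite pair in which $M\otimes\C$ is any given Cartan subalgebra of $V_1$ \cite{Ho,La}. If $G$ is a finite group of automorphisms, a Cartan subalgebra $\t$ of $V_1^G$ is the Lie algebra of a torus of inner automorphisms. So it is a rational subspace of a Cartan subalgebra of $V_1$, and by Lemma~\ref{restrict} we may also arrange that $M\otimes\C=\t$.

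\subsection{Fixed point subalgebras}

The next result extends theorems on holomorphic VOAs \cite{EMS} and on lattice VOAs~\cite{La}.

\begin{prop}\label{fixed}
Let $U$ be pointed and let $h$ be an automorphism of finite order $m$ acting trivially on $A(U)$. Then $U^h$ is pointed.
\end{prop}

\Pf
The VOA $U^h$ is strongly rational \cite{Mi,CM}, so its module category ${\cal C}$ is modular \cite{Hu}. The eigenspaces of $h$ on $U$ form a cyclic group $H=\langle b\rangle$ of $m$ invertible objects with trivial twist. Let ${\cal E}$ be the subcategory they generate. Its centralizer ${\cal E}'$ is the $\langle h\rangle$-equivariantization of the category of $U$-modules \cite{McR}. Since $\langle h\rangle$ is cyclic and fixes every simple object, the simple objects of ${\cal E}'$ are invertible and of dimension~$1$.

By modularity there is a simple object $X$ whose monodromy with $b$ is $e(1/m)$. The object $X\otimes X^*$ lies in ${\cal E}'$, so it is the sum of the invertible $a\in{\cal E}'$ with $a\otimes X\cong X$. Such an $a$ has trivial monodromy with all invertible objects and therefore lies in ${\cal E}''={\cal E}$ \cite{Mu}. Tensoring $X$ with $b^j$ multiplies its twist by $e(j/m)$, so $a$ is trivial. Thus $X$ is invertible. As $X$ and ${\cal E}'$ generate ${\cal C}$, the simple objects of ${\cal C}$ form a group $B$, which we write additively.

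It remains to show that the conformal weights are positive. The categorical dimension $d:B\to\{\pm1\}$ is a character which is trivial on $H^\perp$. Hence $d(x)=e((b',x))$ for some $b'\in H$. By \cite{Hu} there is a constant $\kappa$ such that
$$\ch_a(-1/\tau)=\kappa\sum_{x\in B}d(a)\,d(x)\,e(-(a,x))\,\ch_x(\tau).$$
For $a=b'$ all coefficients are equal. On the imaginary axis we therefore have $\ch_{b'}\geq\ch_a$ for all $a$, so $b'$ has the smallest conformal weight. Since $b'$ is an eigenspace of $h$ in $U$, it is $0$. Hence all dimensions are $1$ and all conformal weights are nonnegative.

Suppose that $a\neq0$ has conformal weight $0$. Then $\langle a\rangle$ is isotropic, and the sum of the corresponding modules is a simple VOA without negative weights \cite{CKL}. Its weight zero space is a commutative algebra graded by $\langle a\rangle$, with $\C$ in degree~$0$. The modules $a$ and $-a$ are contragredient, so there is a unit of degree~$a$. A power of this unit is a nonzero scalar, so the algebra has a nontrivial idempotent. But the weight zero space of such a simple VOA is local \cite{DM3}, a contradiction.
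\eop

\subsection{Reduction and lifting}

Let $P=(U,M)$ be a pair and $I\subset M\otimes\Q$ an isotropic subspace of dimension~$s$. Put $\Gamma=M'\cap I^\perp$ and $H=\varphi(M'\cap I)$. Then $H$ is isotropic and $\varphi(\Gamma)=H^\perp$. The lattice $M_I=(M\cap I^\perp)/(M\cap I)$ has dual $\Gamma/(M'\cap I)$. Together with $U_I=\bigoplus_{a\in H}U(a)$ it forms a pair $P_I$, the {\it reduction\/} of $P$. We have
\begin{equation}\label{red}
W(P_I)=\bigoplus_{\delta\in\Gamma/(M\cap I)}\pi_{\bar\delta}\otimes U(\varphi\delta),
\end{equation}
where $\bar\delta$ is the image of $\delta$ in $M_I'$. If $I=\Q u$ we write $P_u$, $U_u$ and $M_u$.

Choose a basis $u_1,\ldots,u_s$ of $M\cap I$ and dual vectors $v_1,\ldots,v_s\in M\otimes\Q$ spanning an isotropic subspace. Let $h_i$ act on the summand $\delta$ of (\ref{red}) by $e((\delta,v_i))$. The $h_i$ are commuting automorphisms of finite order. They fix the Heisenberg algebra pointwise, and their common fixed points in $U_I$ are $U$. We call $P$ a {\it lift\/} of $P_I$ along $h_1,\ldots,h_s$.

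\begin{prop}\label{lift}
Let $P_0=(U_0,M_0)$ be a pair and $s\leq2$. Let $h_1,\ldots,h_s$ be commuting automorphisms of finite order of $W(P_0)$ which fix the Heisenberg algebra pointwise. Then $P_0$ has a lift along $h_1,\ldots,h_s$. It is unique up to isomorphism, the $v_i$ being determined modulo $I$.
\end{prop}

\Pf
The $h_i$ act on each space $U_0(\varphi\lambda)$, so they act trivially on $A(U_0)$. By Proposition~\ref{fixed} the VOA $U_0^{h_1}$ is pointed. Let $b$ generate the group of eigenspaces of $h_1$ in $U_0$, and let $m$ be its order. If $s=2$, then $h_2$ fixes the elements of $b^\perp\subset A(U_0^{h_1})$, because they are the eigenspaces of $h_1$ in the $U_0(\varphi\lambda)$. Hence $h_2$ maps an element $x$ with $(x,b)=1/m$ to some $x+jb$, and $jb=0$ because $h_2$ preserves $Q$. So Proposition~\ref{fixed} applies again.

Thus the VOA $U$ of common fixed points in $U_0$ is pointed. Put $B=A(U)$. Then $U_0$ is the extension of $U$ by an isotropic subgroup $H\subset B$.

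Let $\Gamma$ be the set of $(\lambda,t)\in M_0'\times\Q^s$ such that the $h_i$ have a common eigenvector of momentum $\lambda$ with eigenvalues $e(t_i)$. The corresponding eigenspace in $U_0(\varphi\lambda)$ is an irreducible $U$-module, whose class we denote by $\varphi(\lambda,t)$. The vertex operators of $W(P_0)$ give nonzero intertwining operators between these modules. So $\Gamma$ is a finitely generated free abelian group, and $\varphi:\Gamma\to H^\perp$ is a surjective homomorphism. We give $(\lambda,t)$ the norm $\lambda^2$. The radical $R=\Gamma\cap\Q^s$ is a direct summand of $\Gamma$, and $\varphi$ identifies $R/\Z^s$ with $H$.

Choose $x_i\in B$ with $(x_i,\varphi(0,t))=-t_i$ modulo $1$ on $R$. Let $N=\Gamma\oplus\bigoplus_i\Z y_i$ and put $\varphi(y_i)=x_i$. We extend the form on $\Gamma$ to a rational form on $N$ so that $\delta^2/2=-Q(\varphi\delta)$ modulo $1$ for all $\delta$ and $(y_i,(0,t))=t_i$. This can be done on a basis of $N$ containing a basis of $R$. Then
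$$|\det N|=|\det M_0'|\,|H|^{-2}=|B|^{-1}.$$
The kernel $M$ of $\varphi:N\to B$ is even, has index $|B|$ in $N$ and lies in $N'$. Comparing covolumes gives $M=N'$. Hence $(U,M)$ is a pair. It is a lift if we take for the $u_i$ the standard basis of $\Z^s$ and for $v_i$ a vector inducing the linear form $t_i$ on $\Gamma$.

In any lift, $U$, $\Gamma$ and $\varphi|_\Gamma$ are as above, and $M'=\Gamma\oplus\bigoplus_i\Z y_i$ with $y_i$ dual to the $u_i$. Consider two lifts. By adding elements of $\Gamma$ to the $y_i$ we make the classes $\varphi(y_i)$ agree. The forms $(y_i,\cdot)$ on $\Gamma$ then differ by integral forms on $M_0'$, and we make them agree by adding elements of $M\cap I^\perp$. Finally the Gram matrices of the $y_i$ differ by an even integral matrix, which we remove by adding elements of $M\cap I$.
\eop


\section{The automorphic products}

In this section $P=(U,M)$ is a pair of signature $(n,2)$ and central charge $28$, with $n\geq2$ and $U_1=0$. We attach an automorphic product to $P$ and describe it at the cusps.

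The functions $F_\delta=\ch_{U(\varphi\delta)}/\eta^{n-2}$ form a modular form of weight $1-n/2$ for the Weil representation of $A(U)$. Its coefficients are nonnegative integers, and $F_0=q^{-1}+(n-2)+\cdots$. Let $c(\delta)$ be the coefficient of $q^{-\delta^2/2}$ in $F_\delta$.

Let $u\in M$ be primitive and isotropic, and let $v\in M\otimes\Q$ be isotropic with $(u,v)=1$. The points of the symmetric domain are written as $v+Z-(Z^2/2)u$ with $Z\in M_u\otimes\C$, and $e^\lambda$ stands for $e((\lambda,Z))$. Theorem~13.3 of \cite{B98} gives the following.

\begin{prop}\label{product}
The theta lift $\Psi$ of $F$ is an automorphic form of weight $n/2-1$ without poles in the symmetric domain. Its zeros are the divisors $\delta^\perp$ with $\delta^2>0$ and $c(\delta)\neq0$. For each Weyl chamber of $M_u$ its expansion at $u$ is a constant multiple of
\begin{equation}\label{prod}
e^{\rho}\prod_{\delta\in(M'\cap u^\perp)/\Z u,\ \bar\delta>0}\big(1-e((\delta,v))\,e^{\bar\delta}\big)^{c(\delta)}.
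\end{equation}
Here $\rho$ is the Weyl vector of the chamber for the modular form given by the characters of the $U_u$-modules divided by $\eta^{n-2}$. \eop
\end{prop}

Now let $I$ be a rational isotropic plane, with vectors $u_1,u_2,v_1,v_2$ as in Section~2.3. Then $V=W(P_I)$ is a holomorphic VOA of central charge $24$ with commuting automorphisms $g=h_1$ and $h=h_2$. We take $u=u_2$, $v=v_2$ and
\begin{equation}\label{coord}
Z=\tau v_1+z-\sigma u_1,\qquad z\in M_I\otimes\C.
\end{equation}
We use a Weyl chamber which contains points with ${\rm Im}\,\sigma$ arbitrarily large and $\tau$, $z$ fixed. The exponent $-(\delta,u_1)$ of $e(\sigma)$ in each factor of (\ref{prod}) is then a nonnegative integer. It vanishes exactly if $\delta\in I^\perp$, and in this case $c(\delta)$ is the dimension of the weight one space of the summand $\delta$ of $V$. Up to a constant we obtain
\begin{equation}\label{FJ}
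\Psi=e\big(\nu\tau+(\beta,z)+\mu\sigma\big)\prod_{\delta\perp I,\ \bar\delta>0}\big(1-e((\delta,v))\,e^{\bar\delta}\big)^{c(\delta)}\,\big(1+O(e(\sigma))\big).
\end{equation}
By \cite[Theorem~10.4]{B98} the component $\mu$ of the Weyl vector is the constant term of $E_2\,\ch_V/24$, that is
\begin{equation}\label{mu}
\mu=(\dim V_1-24)/24.
\end{equation}

Suppose that $V\cong V_\Lambda$, and let $(e(a_j),e(b_j))$ with $0\leq a_j<1$ be the joint eigenvalues of $(g,h)$ on $V_1$. Following \cite{Mas} we define
$$\eta_{g,h}(\tau)=\prod_{j=1}^{24}\Big(q^{B_2(a_j)/4}\prod_{t\in a_j+\Z,\ t>0}\big(1-e(b_j)q^t\big)\Big),$$
where $B_2(x)=x^2-x+1/6$. The common fixed space of $g$ and $h$ in $V_1$ is $M_I\otimes\C$. So $\eta_{g,h}^2$ is a constant times $\eta^{2n-4}$ times a product of Siegel units, and $\eta_{g,h}$ is modular of weight $n/2-1$.

\begin{prop}\label{boundary}
The limit of $\Psi$ for $\sigma\to i\infty$ is finite and nonzero if and only if $V\cong V_\Lambda$. In this case it is a multiple of $\eta_{g,h}$.
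\end{prop}

\Pf
The first statement follows from (\ref{DM}), (\ref{FJ}) and (\ref{mu}). Let $V\cong V_\Lambda$. For $n\geq3$ the form $\Psi$ is holomorphic at the cusps by the Koecher principle, so $\mu=0$ implies $\beta=0$. Since $V_1$ is abelian, only vectors $\delta\in I$ contribute to the product in (\ref{FJ}). Hence the limit is $\eta_{g,h}$ times a power of $q$. Both functions are modular of the same weight, so this power is trivial.
\eop

\begin{prop}\label{singular}
At every cusp the Fourier expansion of $\Psi$ is supported on vectors of norm $0$. If $n\geq3$, then every rational isotropic line lies in a plane $I$ with $W(P_I)\cong V_\Lambda$.
\end{prop}

\Pf
Let $n\geq3$. The first statement holds for all holomorphic forms of singular weight \cite[Section~3]{B95}. As $\Psi$ is not constant, its expansion at $u$ has a nonzero exponent. Together with $u$ this spans a plane at which the limit of $\Psi$ is nonzero, and Proposition~\ref{boundary} applies.

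Let $n=2$. If there is no rational isotropic plane, $\Psi$ is constant by the Koecher principle. Otherwise $\Psi(\tau,\sigma)$ is a modular function in each variable, with unitary multiplier. The cusps of the variable $\sigma$ correspond to isotropic planes. At each of them either $\mu\geq0$, or $V_1=0$ and $\mu=-1$. In the second case the product in (\ref{FJ}) is empty, and $\nu=0$ by modularity in $\tau$. So the polar part of $\Psi$ does not depend on $\tau$. Hence $\Psi(\tau_1,\sigma)-\Psi(\tau_2,\sigma)$ is bounded at all cusps of $\sigma$, and is constant by the maximum principle. It follows that
\begin{equation}\label{split}
\Psi=f_1(\tau)-f_2(\sigma),
\end{equation}
which proves the claim.
\eop


\section{The generalized Kac-Moody algebras}

In this section we show that the products of Section~3 are exactly the twisted denominator functions of bosonic strings.

Let $(U,L)$ be a pair of signature $(r-1,1)$ and central charge $26$, with $r\geq2$ and $U_1=0$. Let $W$ be its vertex algebra.

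\begin{de}\rm
We call $\g=H^1_{\rm BRST}(W)$ a {\it string algebra\/} of rank $r$.
\end{de}

The Lie algebra $\g$ is graded by $L'$, and $\g(0)=L\otimes\C$. For $\alpha\neq0$ the no-ghost theorem (\cite{FGZ}, see also \cite[Section~4]{Mo}) shows that $\dim\g(\alpha)$ is the coefficient of $q^{-\alpha^2/2}$ in $\ch_{U(\varphi\alpha)}/\eta^{r-2}$. This formula does not need $U_1=0$, and it holds separately for each Virasoro direct summand of $U(\varphi\alpha)$.

We will use the following observation twice. For any pair with $U_1=0$ and any rational isotropic vector $u$, the Lie algebra $(U_u)_1$ is abelian. Indeed it is reductive \cite{DM2} and has an automorphism of finite order without nonzero fixed vectors.

As in \cite{HS,Mo}, Borcherds' criterion \cite[Propositions 2.1 and 2.2]{Mo} shows that $\g$ is a generalized Kac-Moody algebra. The one condition which is not formal is that the root spaces of the positive multiples of an isotropic vector $u$ commute. Their bracket is induced by that of $(L_u\otimes\C)\oplus(U_u)_1$, which is abelian.

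We fix a Weyl chamber $C$, so that the positive roots have negative inner product with $C$. Let $\W$ be the Weyl group. Let $\rho$ be the Weyl vector which \cite[Section~10]{B98} attaches to $C$ and the modular form $\ch_{U(\varphi\alpha)}/\eta^{r-2}$.

\begin{de}\rm
A {\it symmetry\/} of $\g$ is an automorphism $h$ of finite order of $W$ which preserves the conformal vector, $L\otimes\C$ and $C$. For $\lambda\in L^h\otimes\Q$ let $\g_\lambda$ be the sum of the $\g(\alpha)$ for which $\alpha$ projects to $\lambda$. The {\it twisted denominator function\/} of $h$ is
$$\Phi_h=e^\rho\prod_{\lambda>0}\det\big(1-e^\lambda h\,|\,\g_\lambda\big).$$
\end{de}

A symmetry fixes $\rho$. By averaging it also fixes an interior point of $C$, so $L^h$ is Lorentzian.

\begin{thm}\label{main}
Let $h$ be a symmetry of a string algebra whose fixed lattice has rank $n\geq2$.
\begin{enumerate}
\item[(i)] $\Phi_h$ is the expansion at a cusp of an automorphic product $\Psi$ on ${\rm O}(n,2)$ of singular weight $n/2-1$, without poles in the symmetric domain. It is supported on vectors of norm $0$.
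\item[(ii)] Up to a constant and a translation, the expansion of $\Psi$ at any other cusp is the twisted denominator function of a symmetry of a string algebra.
\end{enumerate}
\end{thm}

\Pf
(i) Let $E\subset L\otimes\Q$ be the orthogonal complement of $L^h$. By Lemma~\ref{restrict}, $W$ is the vertex algebra of the pair $P_0=(U[E],L^h)$. A vector of weight one and momentum $\alpha\neq0$ in $U[E]$ would make $\alpha\in E$ a root of $\g$. This is impossible, because $E$ is orthogonal to an interior point of $C$. Hence $U[E]_1=E\otimes\C$, and $(U[E]^h)_1=0$.

Let $P$ be the lift of $P_0$ along $h$ given by Proposition~\ref{lift}, with vectors $u$ and~$v$. It satisfies the assumptions of Section~3. For $\delta\in M'\cap u^\perp$ with $\bar\delta\neq0$, the summand $\delta$ in (\ref{red}) is the eigenspace of $h$ with momentum $\bar\delta$ and eigenvalue $e((\delta,v))$. By the no-ghost theorem $c(\delta)$ is therefore the multiplicity of this eigenvalue on $\g_{\bar\delta}$. So the infinite product in (\ref{prod}) is the one in $\Phi_h$.

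It remains to compare the Weyl vectors. The inner product of a Weyl vector with a vector $y$ of norm $-1$ in its chamber is defined as a fixed multiple of a regularized theta integral \cite[Section~10]{B98}. If $y\perp E$, the Siegel theta function of $L$ at $y$ splits into those of the cosets of $L^h$ and the ordinary theta functions of the cosets of $L\cap E$. The latter combine with the $\ch_{U(\varphi\alpha)}/\eta^{r-2}$ to give the characters of the $U[E]$-modules divided by $\eta^{n-2}$. So the integrands for $(U,L)$ and for $P_0$ are equal. The Weyl vector of $P_0$ is thus the projection of $\rho$, which is $\rho$. Now (i) follows from Propositions \ref{product} and~\ref{singular}.

(ii) Let $P=(\tilde U,M)$ be any pair as in Section~3 and $u$ a cusp. If $u$ lies in no rational isotropic plane, $\Psi$ is constant and there is nothing to prove. Otherwise choose a plane $I$ with $u_2=u$. Let $V=W(P_I)$, $g=h_1$ and $\t=M_I\otimes\C$. Then $P_u$ is a lift of $P_I$ along $g$.

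The centralizer of $\t$ in $V_1^g$ is $\t'=\t\oplus(\tilde U_u)_1$. It is abelian, so it is a Cartan subalgebra of $V_1^g$. Write $V$ as the vertex algebra of a pair with Heisenberg algebra~$\t'$, and let $P'=(U',L_1)$ be its lift along $g$. Then $U'_1=0$, so $P'$ defines a string algebra. We denote it by $\g(V,g)$.

Let $E\subset L_1\otimes\Q$ be the subspace orthogonal to the two marked vectors of this lift with $E\otimes\C=(\tilde U_u)_1$. Applying Lemma~\ref{restrict} to $P'$ and $E$ gives a lift of $P_I$ along~$g$. By uniqueness this is $P_u$. Hence $W(P_u)=W(P')$.

The automorphism $e((\delta,v_2))$ of $W(P_u)$ preserves the Cartan subalgebra $(M_u\otimes\C)\oplus(\tilde U_u)_1$ of $\g(V,g)$, and its fixed space there is $M_u\otimes\C$. No root lies in $E$, because $U'[E]_1=E\otimes\C$. So the automorphism fixes an interior point of a Weyl chamber and is a symmetry. By the proof of (i) its twisted denominator function is (\ref{prod}).
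\eop

The case $h=1$ determines the simple roots, by the argument of \cite{HS}.

\begin{prop}\label{simple}
Let $\g$ be a string algebra of rank at least $3$. Then $\rho^2=0$, and the simple roots are the positive roots $\alpha$ with $(\rho,\alpha)=-\alpha^2/2$, each with multiplicity $\dim\g(\alpha)$.
\end{prop}

So if $\rho\neq0$, the imaginary simple roots are the roots on the ray through $\rho$. If $\rho=0$, there are no real roots and the simple roots are the isotropic positive roots.

\medskip

\Pf
The exponents of $\Phi_1$ lie on the boundary of the positive cone. They include $\rho$, and $\rho+\alpha$ for each real simple root $\alpha$. Hence $\rho^2=0$ and $(\rho,\alpha)=-\alpha^2/2$ for these roots. By induction on the height, $(\rho,\alpha)<-\alpha^2/2$ for the other positive real roots.

Suppose that an imaginary simple root $\alpha$ has $(\rho+\alpha)^2\neq0$, and take the shortest such root on its ray. Two positive imaginary roots are orthogonal only if they are proportional and isotropic. So $\alpha$ is not a sum of several pairwise orthogonal imaginary simple roots. By the denominator identity $e^{\rho+\alpha}$ then occurs in $\Phi_1$, a contradiction.

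Conversely, a positive imaginary root with $(\rho,\alpha)=-\alpha^2/2$ is isotropic and orthogonal to $\rho$. It can only be a sum of positive roots on its own ray. Their root spaces commute, so $\alpha$ is simple with its full multiplicity.
\eop

For $w\in\W$ let $\n_w$ be the sum of the $\g(\alpha)$ with $\alpha>0$ and $w^{-1}\alpha<0$. Let $\W^h$ be the centralizer of $h$ in $\W$.

\begin{thm}\label{identity}
Let $h$ be a symmetry of a string algebra of rank at least $3$. If $\rho\neq0$, the twisted denominator identity is
$$\Phi_h=\sum_{w\in\W^h}\det(-h\,|\,\n_w)\;e^{w\rho}\prod_{t>0}\det\big(1-e^{tw\rho}h\,|\,\g(tw\rho)\big).$$
If $\rho=0$, it is
$$\Phi_h=1+\sum_\ell\Big(\prod_{\alpha\in\ell}\det\big(1-e^\alpha h\,|\,\g(\alpha)\big)-1\Big),$$
where $\ell$ runs through the open positive isotropic rays fixed by $h$.
\end{thm}

\Pf
As in \cite{B92}, $e^{-\rho}\Phi_h$ is the alternating trace of $h$ on the homology of the positive part of $\g$. The weights of the homology are the vectors $w(\rho+\gamma)-\rho$, where $\gamma$ is a sum of pairwise orthogonal imaginary simple roots \cite{Ju}. Only weights fixed by $h$ contribute.

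If $\rho=0$, these weights are isotropic. An isotropic vector is a sum of positive roots only if they all lie on its ray. This gives the second formula.

If $\rho\neq0$, the exponents of $\Phi_h$ lie on the rays through the $w\rho$. Such a ray determines $w$, so it is fixed by $h$ only if $w\in\W^h$. For such a $w$ we apply
$$\det(1-e^\lambda h\,|\,\g_\lambda)=\det(-e^\lambda h\,|\,\g_\lambda)\,\det(1-e^{-\lambda}h\,|\,\g_{-\lambda})$$
to the spaces $\g_\lambda\subset\n_w$. This writes $\Phi_h$ as $\det(-h\,|\,\n_w)\,e^{w\rho}$ times the product for the chamber $wC$. The positive roots for $wC$ have negative inner product with $w\rho$ unless they are multiples of it. So the terms on the ray through $w\rho$ are as stated.
\eop


\section{Commuting pairs}

In this section we reformulate the results in terms of holomorphic VOAs and apply them to Conway's group.

Let $g$ and $h$ be commuting automorphisms of finite order of a holomorphic VOA $V$ of central charge $24$. Let $\t$ be a Cartan subalgebra of $V_1^{\langle g,h\rangle}$ and $k=\dim\t$. Write $V$ as the vertex algebra of a pair with Heisenberg algebra $\t$. Its lift along $g,h$ satisfies the assumptions of Section~3 with $n=k+2$. We denote its automorphic product in the coordinates (\ref{coord}) by $\Phi_{g,h}(\tau,z,\sigma)$. By Proposition~\ref{lift} this function is well defined up to a constant factor and a real translation of~$\sigma$. We write $\sim$ for equality in this sense.

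\begin{thm}\label{moonshine}
The function $\Phi_{g,h}$ is an automorphic product of singular weight $k/2$ and a twisted denominator function of $\g(V,g)$. For $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in{\rm SL}_2(\Z)$,
$$\Phi_{g^ah^c,\,g^bh^d}(\tau,z,\sigma)\sim(c\tau+d)^{-k/2}\,\Phi_{g,h}\Big(\frac{a\tau+b}{c\tau+d},\frac{z}{c\tau+d},\sigma-\frac{cz^2}{2(c\tau+d)}\Big).$$
If $k=0$, then $\Phi_{g,h}=f_1(\tau)-f_2(\sigma)$, and $f_1$ and $f_2$ are Hauptmoduls unless one of them is constant.
\end{thm}

\Pf
The first statement is contained in Proposition~\ref{product} and the proof of Theorem~\ref{main}(ii). Replace $(v_1,v_2)$ by $(av_1+cv_2,\,bv_1+dv_2)$ and $(u_1,u_2)$ by the dual basis. The same pair is then a lift along $g^ah^c,g^bh^d$. The point with new coordinates $(\tau,z,\sigma)$ is $c\tau+d$ times the point whose old coordinates appear on the right. The formula follows from the homogeneity of $\Psi$.

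Let $k=0$, so that (\ref{split}) holds, and suppose that $f_1$ and $f_2$ are not constant. Then the multipliers in each variable are trivial, so $f_1$ and $f_2$ are modular functions. The zero set of $\Psi$ is a union of graphs $\sigma=\gamma\tau$ with $\gamma\in{\rm GL}_2(\Q)^+$, and $f_1=f_2\circ\gamma$ for each of them. Suppose that $f_1(\tau_1)=f_1(\tau_2)$ is a value of $f_2$. This excludes only finitely many values. Then $\gamma_1\tau_1=\gamma_2\tau_2$ for two of the graphs, and $\gamma_2^{-1}\gamma_1$ preserves $f_1$. Hence $f_1$ has degree one on the quotient by its stabilizer. The same argument applies to $f_2$.
\eop

If $V_1=0$, the factors of (\ref{prod}) with $(\delta,u_1)=-1$ give $\Phi_{g,h}\sim e(-\sigma)-T(\tau)+O(e(\sigma))$, where $T$ is the graded trace of a lift of $h$ on the $g$-twisted module. So $T$ is constant or a Hauptmodul. For the moonshine module this is the genus zero part of Carnahan's theorem \cite{Ca}.

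\begin{cor}\label{leech}
Up to a translation, every twisted denominator function with $n\geq3$ is a function $\Phi_{g,h}$ for $V=V_\Lambda$, and $n$ is even. For every commuting pair in ${\rm Co}_0$ with a nonzero common fixed vector, $\eta_{g,h}$ is a boundary value of a holomorphic automorphic product of singular weight.
\end{cor}

\Pf
The first claim follows from Proposition~\ref{singular}.

The group ${\rm Co}_0$ is perfect with trivial Schur multiplier, so it lifts to ${\rm Spin}(24)$. Let $\Z^2$ act on $\Lambda\otimes\R$ through $g$ and $h$. As the determinants are $1$, the multiplicities of the three nontrivial real characters have the same parity. If they were odd, the lifts of $g$ and $h$ to ${\rm Spin}(24)$ would anticommute. So they are even, and then the dimension $n-2$ of the fixed space is even too.

For the last claim it suffices, by Proposition~\ref{boundary}, to lift a commuting pair to ${\rm Aut}(V_\Lambda)={\rm Hom}(\Lambda,\C^*).{\rm Co}_0$. Choose a lift $g$ of finite order acting trivially on $V_{\Lambda^g}$, and any lift $h$. Their commutator is a character of $\Lambda/\Lambda^g\cong(1-g)\Lambda$. Since $\C^*$ is divisible, it can be removed by multiplying $h$ by a character of $\Lambda$. The centralizer of $g$ is a finite extension of a torus, so $h$ can then be chosen of finite order.
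\eop

For a newform $f$ let $S(f)$ be the span of the functions $f_\chi(d\tau)$, where $f_\chi$ is the newform attached to a Dirichlet twist of $f$ and $d\in\Q_{>0}$. The space of all modular forms of a given positive integral weight for congruence subgroups is the direct sum of the Eisenstein space and the distinct spaces $S(f)$. Each summand is stable under ${\rm GL}_2(\Q)^+$.

\begin{thm}\label{hecke}
Let $\Psi$ be a holomorphic automorphic product of singular weight on ${\rm O}(n,2)$, with $n\geq4$ even. Then its boundary values at all one-dimensional cusps lie in one and the same summand. In particular, for every commuting pair in ${\rm Co}_0$ with a nonzero common fixed vector, $\eta_{g,h}$ is an Eisenstein series or lies in a single $S(f)$. It is therefore an eigenfunction of $T_p$ for all primes $p$ congruent to $1$ modulo a suitable integer.
\end{thm}

\Pf
The spin group $G$ of the lattice has $\Q$-rank $2$ and trivial congruence kernel \cite{Rag,PR}. So $\Psi$ defines an automorphic form on the adelic group of $G$. The space of automorphic forms is a direct sum of submodules indexed by the classes of cuspidal data \cite[Chapter~III]{MW}. The components of $\Psi$ are therefore again holomorphic of singular weight.

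Boundary values are constant terms along the stabilizer of an isotropic plane. Its Levi subgroup contains ${\rm SL}_2$ as a normal subgroup, and its other simple factors are anisotropic. If a cuspidal datum is not supported on this Levi subgroup, the boundary values of its component are orthogonal to cusp forms. If it is, they are cusp forms, and all their constituents have the same Satake parameters for ${\rm SL}_2$ at almost all primes. By \cite[Theorem~4.1.2]{Ram} they then lie in a single $S(f)$.

Collecting components we obtain $\Psi=\sum\Psi_S$, where $S$ runs through the summands and all boundary values of $\Psi_S$ lie in $S$. This decomposition is unique, because a form of singular weight is determined by its boundary values.

By \cite[Theorem~1.2]{WW2} the zeros of $\Psi$ are simple, and $\Psi$ changes sign under the reflection in each component of its divisor. By uniqueness each $\Psi_S$ changes sign too, so it vanishes on the divisor of $\Psi$. The Koecher principle shows that $\Psi_S/\Psi$ is constant. Hence only one $\Psi_S$ is nonzero.
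\eop

We close with two examples and a consequence for VOAs.

\begin{rem}\rm
The algebra of \cite{HS} is $\g(V_\Lambda,g)$ for some $g$. Its imaginary simple roots all have multiplicity $12$, so $g$ has two eigenspaces of dimension $12$ and lifts an involution of cycle shape $2^{12}$. Up to conjugation the choice of the lift only affects the vector $v_1$. Thus every element of the centralizer of this involution in ${\rm Co}_0$ gives a twist of their identity which is an automorphic product of singular weight. For example $M_{24}$ contains four-groups $\langle g,h\rangle$ in which $g$ and $gh$ have shape $2^{12}$, and $h$ has shape $1^82^8$ or $2^{12}$. They give products on ${\rm O}(10,2)$ and ${\rm O}(8,2)$ with boundary values $\eta(\tau/2)^4\eta(\tau)^4$ and $\eta(\tau)^6$.
\end{rem}

\begin{rem}\rm
Not all $\Phi_{g,h}$ are twists of the fake monster algebra. An element $h$ of shape $3^8$ in $M_{24}$ commutes with an element $g$ of shape $1^63^6$, and $\langle g,h\rangle$ has orbits of lengths $3,3,9,9$. Hence $\eta_{g,h}(3\tau)=\eta(3\tau)^2\eta(9\tau)^2$. This is the newform of weight~$2$ and level $27$, and the level of each of its twists is divisible by $27$. No Frame shape of ${\rm Co}_0$ gives an eta product of weight $2$ with such a level (see the list in \cite{Ko}). By Theorem~\ref{hecke} no rational similarity takes $\Phi_{g,h}$ to one of the products of \cite{WW1}.
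\end{rem}

\begin{rem}\rm
Let $U$ be a pointed VOA of central charge $c\leq23$ with $U_1=0$, and suppose that $A(U)$ is generated by at most $27-c$ elements. By \cite[Corollary~1.10.2]{Ni} there is a pair $(U,M)$ of signature $(26-c,2)$. Proposition~\ref{singular} then shows that $U\cong V_{\Lambda_G}^G$, where $G\subset{\rm Aut}(V_\Lambda)$ is a finite abelian group on two generators and $\Lambda_G$ is its coinvariant lattice. In particular $c$ is even.
\end{rem}

\end{document}
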